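\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ent}{\mathbf H}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\pr}{pr}

\title{On planar sets with subquadratically many angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a set of $N$ points in the plane which determines at most $N^{2-\epsilon}$ distinct angles lies on a line or a circle, apart from a number of points bounded in terms of $\epsilon$ alone. The exponent $2$ is best possible. This confirms a conjecture of Konyagin, Passant and Rudnev, up to the value of the bound on the number of exceptional points.

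That bound comes from a sum-product theorem, with exponent $2-\epsilon$, for a bounded number of M\"obius maps with distinct zeros and poles. The proofs combine the product formula in number fields with entropy and determinant estimates.
\end{abstract}

\maketitle

\section{Introduction}

Which sets of $N$ points in the plane determine far fewer than $N^2$ distinct angles? Two types of example are known. One consists of equally spaced points on a circle, to which the centre may be added. In the other, all the points but two lie on a line, and the last two are mirror images in this line and see the rest at equal angular steps. Both have $O(N)$ angles. By contrast, $O(N^2)$ angles can be achieved in many ways, for instance on any conic or on a logarithmic spiral \cite{FK,KPR}. Konyagin, Passant and Rudnev \cite{KPR} tentatively conjectured that a large set with fewer than $N^{2-\epsilon}$ angles must have the shape of one of the two examples. We prove this up to a bounded number of points.

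The symbols $O,\Omega,\ll,\gg$ have their usual meaning, and implied constants may depend on $\epsilon$. We write $\E_F$ for the average over a finite set $F$, and $\|\cdot\|_{L^p(F)}$ for the corresponding norms.

The lower bounds in the literature are far from quadratic. It is shown in \cite{KPR} that a set in convex position, not contained in a circle, has $\Omega(N^{5/4})$ angles. Roche-Newton \cite{RN} obtained $\Omega(N^{29/28})$ for Cartesian products. Bhowmick, Roche-Newton and Warren \cite{BRW} recently proved that every large set not of the two shapes above has $N^{1+c}$ angles at a single vertex, for a small unspecified $c>0$. When all but a few points lie on a line or circle, the question becomes a sum-product problem. This case is singled out in \cite{KPR}, where a circle with one further point is treated by means of convexity estimates, with exponent $13/10-\epsilon$.

Our first theorem gives the optimal exponent in this sum-product problem, once a sufficiently large constant number of maps is available.

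\begin{theorem}\label{t:mob}
For every $\epsilon>0$ there is an integer $m$ with the following property. Let $\phi_1,\dots,\phi_m$ be complex M\"obius maps whose zeros and poles are $2m$ distinct points, and let $\psi_1,\dots,\psi_m$ be arbitrary M\"obius maps. Let $A$ be a finite set of at least $m$ points of the Riemann sphere, containing no zero or pole of these maps. Then the product sets satisfy
\[
\max_{j\le m}|\phi_j(A)\psi_j(A)|\ge |A|^{2-\epsilon}.
\]
\end{theorem}

With its help we obtain the main result of the paper.

\begin{theorem}\label{t:main}
For every $\epsilon>0$ there is a constant $C(\epsilon)$ such that if an $N$-point set $P\subset\R^2$ determines at most $N^{2-\epsilon}$ distinct angles, then all but at most $C(\epsilon)$ points of $P$ lie on one line or one circle.
\end{theorem}

Thus adding a constant number of points off a line or circle to any set lying on it already forces almost $N^2$ angles. For sets with fewer exceptional points than this we have the following.

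\begin{corollary}\label{c:exact}
Suppose that an $N$-point set $P\subset\R^2$ is contained neither in a circle together with its centre, nor in a line together with two points symmetric about it. Then $P$ determines $\Omega(N^{13/10-\epsilon})$ distinct angles.
\end{corollary}

\subsection{Discussion}

The basic strategy is taken from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. One moves the configuration into a number field, uses the product formula to show that certain subsets are distributed like the whole set at most places, and treats bounded and unbounded heights separately. Passing to an extremal subconfiguration in order to control small residue classes, as we do in Section \ref{s:main}, is also an idea from \cite{OAI}.

That strategy lets the vertex range over the whole set. In Theorem \ref{t:mob} there are only $m$ vertices, and the points of $A$ may have arbitrarily larger height than they do. We replace the extremal subconfiguration by an entropy lemma. It cuts $A$ into large parts, on which each $\log|\phi_j|_v$ varies no more than $\log|\psi_j|_v$ does on the bulk of $A$. Its proof optimises an entropy functional, in the spirit of \cite{GGMT}. We then compare two applications of the product formula, one to $A$ and one to the zeros and poles alone. They show that $A$ is distributed like the zeros and poles, and this turns out to be incompatible with small product sets.

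To apply Theorem \ref{t:mob} we must first find a conic containing many points of $P$. For this we apply the product formula to determinants whose entries are directions. We estimate these by a low rank perturbation, of the kind used for matrices with displacement structure \cite{BT}.

\begin{remark}
The conjecture in \cite{KPR} predicts at most two exceptional points. We do not prove this. Our $C(\epsilon)$ comes from a compactness argument and is not explicit. Also, unlike \cite{BRW}, we count the angles at all vertices together.
\end{remark}

\begin{remark}
Theorem \ref{t:mob} fails if the maps may share a pole. The sum-product counterexample of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} has the form $A=GB$, where $G$ is a box of units and $B$ a box of algebraic integers. For every integer $t$ in a smaller box, $A+t\subseteq GB'$ with $B'$ a somewhat larger box than $B$. Their estimate therefore gives $|(A+t)(A+t)|\le|A|^{2-c}$ for arbitrarily many $t$.
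\end{remark}

\section{Proof of Theorem \ref{t:mob}}

Suppose that the theorem fails for some $\epsilon\in(0,1)$. Then there is a sequence of counterexamples with $m\to\infty$ and $N=|A|\to\infty$. The notation $o(\cdot)$ refers to this sequence, and we pass to subsequences freely. Each counterexample is witnessed by finitely many polynomial equations and inequations over $\Q$. By the Nullstellensatz we may assume that it is defined over a number field $K$ containing $i$. The field varies along the sequence, and no constant depends on it.

\subsection{Definitions}\label{ss:def}

At each place $v$ of $K$ we use the absolute value extending the standard one on $\Q_v$. \emph{Every sum $\sum_v$ carries the weights $[K_v:\Q_v]/[K:\Q]$.} The infinite places are complex and have total weight $1$. For $u\in K^*$, the product formula and the Weil height are
\[
\sum_v\log|u|_v=0,\qquad h(u)=\sum_v\log^+|u|_v=\frac12\sum_v\big|\log|u|_v\big|.
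\]
Recall that $h(uu')\le h(u)+h(u')$ and $h(u+u')\le h(u)+h(u')+\log2$.

A \emph{wall} at $v$ is a partition of the projective line over $K_v$ into a disc and its complement. We denote a wall by either of its sides $D$. At a finite place, give each wall the mass $-\log|\varpi|_v$, where $\varpi$ is a uniformiser. At a complex place, give the discs with centre $o$ and radius $r$ the measure $d^2o\,dr/(\pi r^3)$. Both measures are M\"obius invariant: the first counts edges of the Bruhat--Tits tree, and the second is the Crofton measure on planes in hyperbolic space. Let $dD$ be their weighted sum over all places.

Let $\phi$ be a M\"obius map over $K$ with zero $x$ and pole $x'$, and put $\ell_v=\log|\phi|_v$. The walls separating $x$ from $x'$ fall into nested families $\{f_\omega<t\}$, $t\in\R$, on which the measure is $d\omega\,dt$. A finite place gives a single index $\omega$, with $f_\omega=\ell_v$. At a complex place, write $(o,r)=e^t(\omega,1)$ in the coordinate $\phi$. Then $\omega$ is uniformly distributed in the unit disc, and $\{f_\omega<t\}=\{|e^{-t}\phi-\omega|<1\}$. In both cases the indices belonging to $v$ have total measure equal to the weight of $v$. We have
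\begin{equation}\label{e:lambda}
|f_\omega-\ell_v|\le\lambda_\omega,\qquad \int\lambda_\omega\,d\omega\ll1,
\end{equation}
with $\lambda_\omega=0$ at finite places and $\lambda_\omega=\log\frac2{1-|\omega|}$ at complex ones. By rotational symmetry, the mean of $f_\omega-\ell_v$ over the indices belonging to $v$ is a constant function. The product formula therefore gives, for any four distinct $K$-points,
\begin{equation}\label{e:four}
\int\big(1_D(x)-1_D(x')\big)\big(1_D(y)-1_D(y')\big)\,dD=\int\big(f_\omega(y')-f_\omega(y)\big)\,d\omega=0,
\end{equation}
and the integrals converge absolutely.

Let $\mu$ be the uniform probability measure on $A$. Let $\W_\sigma$ be the set of walls both of whose sides have $\mu$-measure at least $\sigma$, and let $T_\sigma$ be its measure. If $\sigma N>1$, each such wall has two points of $A$ on either side, so $T_\sigma<\infty$. Finally, let $x_j,x_j'$ be the zero and pole of $\phi_j$, let $\nu_j$ be the uniform probability measure on these two points, and let $\nu$ be the average of the $\nu_j$.

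\subsection{Partitioning $A$}

The following lemma, like all later ones, is proved in Section \ref{s:lem}.

\begin{lemma}\label{l:ent}
There is $\sigma_0=\sigma_0(\epsilon)>0$ with the following property. Let $A,B$ be subsets of an abelian group with $|A|,|B|\le N$ and $|A+B|\le N^{-\epsilon/2}|A||B|$. Then $A$ and $B$ have partitions satisfying the following.
\begin{enumerate}[(i)]
\item Let $a\in A$ and $b\in B$ be uniform and independent, and let $Z,Z'$ be the parts containing them. With probability at least $\epsilon/8$, the sum $a+b$ has at least $N^{\epsilon/8}$ representations in $Z+Z'$.
\item Let $\ell$ be a homomorphism to $\R$ which maps all but at most $2\sigma_0|B|$ elements of $B$ into an interval of length $s$. Then $\|\ell-\E_F\ell\|_{L^3(F)}\ll s$ for every part $F$ of either partition.
\end{enumerate}
\end{lemma}

All heights in this section are compared with the scale
\[
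S=1+T_{\sigma_0}.
\]
Fix $j$. Let $s_v$ be the length of the shortest interval containing the values of $\log|\psi_j|_v$ at all but at most $2\sigma_0N$ points of $A$. For the families $f_\omega$ attached to $\psi_j$, the set of $t$ with $\{f_\omega<t\}\in\W_{\sigma_0}$ has length at least $s_v-2\lambda_\omega$. Hence $\sum_vs_v\ll S$.

Apply Lemma \ref{l:ent} in $K^*$ to $\phi_j(A)$ and $\psi_j(A)$. This gives two partitions of $A$. We keep the second, and from the first we keep the parts with at least $N^{\epsilon/8}$ points. While the set $A'$ of remaining points has size at least $N^{1-\epsilon/2}$, the lemma applies to $\phi_j(A')$ and $\psi_j(A)$, and yields a further part with at least $N^{\epsilon/8}$ points satisfying (ii). At the end, the remaining points become singletons. The first partition now has $o(N)$ parts.

Choose $j\le m$ and $y,b\in A$ uniformly and independently. Let $Z$ be the part containing $y$ in the first partition for $j$, and $Z'$ the part containing $b$ in the second. From now on $\ell_v$ and $f_\omega$ refer to $\phi_j$. Put
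\[
U_v=\ell_v(y)-\E_Z\ell_v,\qquad U_v'=\log|\psi_j(b)|_v-\E_{Z'}\log|\psi_j|_v.
\]
Conditionally on each $j$ we have
\begin{equation}\label{e:U}
\|U_v\|_3+\|U_v'\|_3\ll s_v,\qquad\sum_vs_v\ll S.
\end{equation}
Moreover, the event $\G$ that $\phi_j(y)\psi_j(b)$ has at least $N^{\epsilon/8}$ representations in $\phi_j(Z)\psi_j(Z')$ has probability at least $\epsilon/8$.

\subsection{Equidistribution}

\begin{definition}
Let $\xi$ be a function of $(j,y,b)$ which determines $j$ and $Z$. Let $\mu_\xi$ be the conditional law of $y$ given $\xi$, and let $y'$ be a second, conditionally independent, point with this law. We call $\xi$ a \emph{sampling} if $\Prob(y=y'\mid j)=o(1)$, uniformly in $j$.
\end{definition}

Given $j$, each value of $\xi$ contributes at most $1/N$ to this probability. In particular $(j,Z)$ is a sampling.

\begin{proposition}\label{p:equi}
For every sampling $\xi$ and every fixed $\sigma>0$,
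\begin{equation}\label{e:var}
\int_{\W_\sigma}\E\big(\mu_\xi(D)-\nu(D)\big)^2\,dD=o(S).
\end{equation}
Furthermore,
\begin{equation}\label{e:mean}
\E\sum_v\big|\E(U_v\mid\xi)\big|=o(S).
\end{equation}
\end{proposition}

\begin{proof}
We may take $\sigma<1/6$. Let $V(D)$ be the integrand in \eqref{e:var}, and define
\begin{align*}
e(D)&=\Prob\big(D\text{ separates }x_j\text{ from }x_j',\ y\in D,\ y'\notin D\big),\\
g(D)&=\Prob\big(y\ne y',\ D\text{ separates }\{y,y'\}\text{ from }\{x_j,x_j'\}\big),\\
\Theta(D)&=\Prob(x_j,x_j'\in D)-\E_{k\ne l}\,\nu_k(D)\nu_l(D).
\end{align*}
Since $y$ and $y'$ are exchangeable,
\begin{equation}\label{e:ge}
g(D)-e(D)=\E\Big[1_{y\ne y'}\big(1_D(y)-1_D(x_j)\big)\big(1_D(y')-1_D(x_j')\big)\Big].
\end{equation}
Also $2\Theta(D)$ is the mean of $(1_D(p)-1_D(q))(1_D(p')-1_D(q'))$, where $k\ne l$ are random and $(p,p')$, $(q,q')$ are random orderings of $\{x_k,x_k'\}$, $\{x_l,x_l'\}$. Thus none of these functions depends on the choice of side. As the zeros and poles are distinct, \eqref{e:four} gives
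\[
\int g=\int e,\qquad\int\Theta=0.
\]
Each of $y,y'$ is independent of $j$, so expanding \eqref{e:ge} gives, uniformly in $D$,
\begin{equation}\label{e:expand}
g-e-\Theta=\E\mu_\xi(D)^2-2\mu(D)\nu(D)+\nu(D)^2+o(1)=V+o(1).
\end{equation}

We next bound $\int e=\frac12\E\int|f_\omega(y)-f_\omega(y')|\,d\omega$. The points $y,y'$ lie in the same part $Z$, so given $j$ we have $\|f_\omega(y)-f_\omega(y')\|_2\ll s_v+\lambda_\omega$. Within one nested family, the sides of $\mu$-measure less than $\sigma$ have a union of measure at most $2\sigma$. So with probability at least $1-4\sigma$, no wall of this family outside $\W_\sigma$ separates $y$ from $y'$. By \eqref{e:lambda}, \eqref{e:U} and Cauchy--Schwarz,
\begin{equation}\label{e:e}
\int e\ll S,\qquad\int_{\W_\sigma^c}e\ll\sqrt\sigma\,S.
\end{equation}

Consider $\Phi=g-e-(1-3\sigma)\Theta$, which has integral zero. If $\mu(D)<\sigma$, then
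\[
g(D)\ge(1-2\sigma-o(1))\,\Prob(x_j,x_j'\in D)\ge(1-3\sigma)\Theta(D).
\]
Hence $\Phi\ge-e$ outside $\W_\sigma$. On $\W_\sigma$ we use \eqref{e:expand}, which gives $\Phi\ge\frac12V-3\sigma e-o(1)$. It follows that
\begin{equation}\label{e:V}
\int_{\W_\sigma}V\ll\sqrt\sigma\,S+o(T_\sigma).
\end{equation}

To bound $T_\sigma$, let $D\in\W_\sigma$ and condition on $j$. If $D$ does not separate $x_j$ from $x_j'$, the event defining $g$ has probability at least $\sigma^2-o(1)$, by Jensen's inequality. If it does, the conditional contribution to $e+V$ is at least
\[
\E\big[\mu_\xi(D)(1-\mu_\xi(D))\big]+\operatorname{Var}\mu_\xi(D)=\mu(D)(1-\mu(D))\ge\sigma/2.
\]
Thus $g+e+V\ge\sigma^2/2$ on $\W_\sigma$, and $\sigma^2T_\sigma\ll S+\int_{\W_\sigma}V$. Together with \eqref{e:V}, this shows that eventually
\[
T_\sigma\ll\sigma^{-2}S,\qquad\int_{\W_\sigma}V\ll\sqrt\sigma\,S.
\]
Since $\W_\sigma$ grows as $\sigma$ decreases, \eqref{e:var} follows.

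For \eqref{e:mean}, let $\mu_Z$ be the uniform measure on $Z$. As $\ell_v$ is the mean of $f_\omega$ up to a constant, $\sum_v|\E(U_v\mid\xi)|$ is at most the integral of $|\mu_\xi(D)-\mu_Z(D)|$ over the walls separating $x_j$ from $x_j'$. The walls in $\W_\sigma$ contribute $o(S)$ on average, by Cauchy--Schwarz, the bound on $T_\sigma$, and \eqref{e:var} for the samplings $\xi$ and $(j,Z)$. For the other walls use
\[
\E\big(|\mu_\xi(D)-\mu_Z(D)|\;\big|\;j,Z\big)\le\E_Z|1_D-\mu_Z(D)|=2\mu_Z(D)(1-\mu_Z(D)).
\]
By \eqref{e:e} for the sampling $(j,Z)$, they contribute $O(\sqrt\sigma S)$. Now let $\sigma\to0$.
\end{proof}

\subsection*{Conclusion of the proof of Theorem \ref{t:mob}}

We first find large sets on which $\phi_j$ has ratios of small height. Let $\xi_1=(j,Z,Z',\phi_j(y)\psi_j(b))$ on $\G$, and $\xi_1=(j,Z)$ off $\G$. Let $\xi_2=(j,Z,b,1_\G)$. Both are samplings. Indeed, on $\G$ the law $\mu_{\xi_1}$ is uniform on at least $N^{\epsilon/8}$ points, and off $\G$ there are $o(N)$ values of $\xi_1$ for each $j$. Likewise $\xi_2$ takes $o(N)$ values for each $(j,b)$, and $(j,b)$ is independent of $y$.

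Condition on $j$ and put $W_i=\E(U_v\mid\xi_i)$. The variable $1_\G(U_v+U_v')$ is determined by $\xi_1$, and $1_\G U_v'$ is determined by $\xi_2$. By H\"older's inequality, \eqref{e:U} and $\|W_i\|_{3/2}^2\le\|W_i\|_1\|W_i\|_3$,
\[
\E\,1_\G U_v^2=\E\,1_\G W_1(U_v+U_v')-\E\,1_\G W_2U_v'\ll\big(\|W_1\|_1+\|W_2\|_1\big)^{1/2}s_v^{3/2}.
\]
Take square roots, sum over $v$ and average over $j$. H\"older's inequality and \eqref{e:mean} give $\E\,1_\G\sum_v|U_v|=o(S)$. So for some $\eta=o(1)$, the event $\mathcal T=\{\sum_v|U_v|\le\eta S\}$ has probability at least $\epsilon/10$. This event depends only on $j$ and $y$.

Apply \eqref{e:var} to the sampling $(j,Z,1_{\mathcal T})$, whose conditional laws are uniform measures on subsets of $A$. From now on, let $\sigma\to0$ slowly enough for \eqref{e:var} to remain true. Note that $V=\E(\mu_\xi-\mu)^2+(\mu-\nu)^2$. By Markov's inequality, for $\Omega(m)$ values of $j$ there is a set $E_j\subseteq A$, with uniform measure $\mu_j$, such that $|E_j|\to\infty$ and
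\begin{gather}
h\big(\phi_j(y)/\phi_j(y')\big)=o(S)\quad\text{for all }y,y'\in E_j,\label{e:tight}\\
\int_{\W_\sigma}\big(\mu_j(D)-\mu(D)\big)^2+\big(\nu(D)-\mu(D)\big)^2\,dD=o(S).\label{e:close}
\end{gather}

\textbf{The scale is bounded.} Fix such a $j$, and define $e$ and $g$ as before, now with $y,y'$ independent and uniform in $E_j$. Then $\int g=\int e\le o(S)+O(1)$, by \eqref{e:lambda} and \eqref{e:tight}. By \eqref{e:close}, all walls in $\W_{\sigma_0}$, apart from a set of measure $o(S)$, have $\mu_j$-measure at least $\sigma_0/2$ on either side. For these walls $e+g\gg1$. Hence $T_{\sigma_0}\ll1+o(S)$, that is, $S\ll1$.

\textbf{One complex place.} For random distinct $y,y'\in E_j$ put $u=\phi_j(y)/\phi_j(y')$. Now $h(u)=o(1)$, and so $h(1/(u-1))\le1$. By Markov's inequality there are a complex place $v$ and a set $J$ of $\Omega(m)$ indices with the following properties. For $j\in J$, the unweighted contribution of $v$ to \eqref{e:close} is $o(1)$, and
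\begin{equation}\label{e:u}
\E\big|\log|u|_v\big|=o(1),\qquad\E\log^+\frac1{|u-1|_v}\ll1.
\end{equation}
Embed everything in the Riemann sphere by means of $v$. Choose the coordinate so that $A\subset\C$ and the unit disc is a smallest closed disc containing at least half of $A$. Along a subsequence, $\mu$ converges weakly to a measure $\mu_\infty$. This gives mass at least $1/2$ to the closed unit disc and at most $1/2$ to each open disc of radius $1/2$, so it is not a point mass.

We claim that $\nu\to\mu_\infty$, and that $\mu_j\to\mu_\infty$ for any choice of $j\in J$. Let $\rho$ be a subsequential limit of one of these sequences. By Fatou's lemma, $\rho(D)=\mu_\infty(D)$ for almost every disc with $0<\mu_\infty(D)<1$. Therefore $\mu_\infty(D)\le\rho(D)$ for almost every small spherical cap. Integrating over the centres and shrinking the radius gives $\mu_\infty\le\rho$. Both are probability measures, so they are equal.

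Since $\nu\to\mu_\infty$ and $|J|\gg m$, we can choose $j\in J$ so that $x_j\to x$ and $x_j'\to x'$, with $x$ in the support of $\mu_\infty$. Let $p\ne x$ be another point of the support. Recall that $u$ is the cross-ratio
\[
u=\frac{(y-x_j)(y'-x_j')}{(y-x_j')(y'-x_j)}.
\]
If $x'\ne x$, then $|u|\le1/2$ whenever $y$ and $y'$ lie in small fixed neighbourhoods of $x$ and $p$ respectively. If $x'=x$, then $u\to1$ uniformly for $y,y'$ in a small fixed neighbourhood of $p$. Each of these events has probability bounded away from zero, because $\mu_j\to\mu_\infty$. In either case \eqref{e:u} fails. This proves Theorem \ref{t:mob}.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Identify the plane with $\C$. As in \cite{BRW}, we encode the direction of the line $pq$ by
\[
d(p,q)=\frac{p-q}{\bar p-\bar q},\qquad\text{so that}\qquad\frac{d(x,p)}{d(x,q)}=e^{\pm2i\angle pxq}.
\]
Let $\mathcal R(P)$ be the set of these ratios, over $x\in P$ and $p,q\in P\setminus\{x\}$. If $P$ has $k$ distinct angles, then $|\mathcal R(P)|\le2k+1$. A \emph{conic} will mean the zero set of a nonzero real polynomial of degree at most two.

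\begin{proposition}\label{p:conic}
Let $0<\epsilon<1$ and let $N$ be sufficiently large. If $|P|=N$ and $|\mathcal R(P)|\le N^{2-\epsilon}$, then some conic contains more than $N^{1-\epsilon/10}$ points of $P$.
\end{proposition}

We first deduce the main results, and then prove the proposition.

\subsection{Applying Theorem \ref{t:mob}}

By enlarging $C(\epsilon)$ and decreasing $\epsilon$, we may assume that $N$ is large and $|\mathcal R(P)|\le N^{2-\epsilon}$. By Proposition \ref{p:conic}, some line or nondegenerate conic $\Gamma$ contains $\Omega(N^{1-\epsilon/10})$ points of $P$. Let $A$ be the set of these points. Even after removing $O(1)$ of them,
\[
|A|^{2-\epsilon/2}>|\mathcal R(P)|+N.
\]
Let $m$ be given by Theorem \ref{t:mob} for $\epsilon/2$.

\emph{Lines.} Let $\Gamma=\R$. If $2m$ points of $P$ lie off $\Gamma$, choose $x_1,\dots,x_m$ on the same side of it. The maps $\phi_j(a)=(a-x_j)/(a-\bar x_j)$ have distinct zeros and poles, and agree with $d(x_j,a)$ on $\Gamma$. With $\psi_j=1/\phi_j$ we have $\phi_j(A)\psi_j(A)\subseteq\mathcal R(P)$. This contradicts Theorem \ref{t:mob}.

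\emph{Circles.} Let $\Gamma$ be the unit circle. If $2m+1$ points of $P$ lie off $\Gamma$, choose nonzero $x_1,\dots,x_m$ on the same side of it. For distinct $a,b\in A$,
\[
\frac{d(a,x_j)}{d(a,b)}=\phi_j(a)\psi_j(b),\qquad\phi_j(a)=\frac{a-x_j}{1-\bar x_ja},\quad\psi_j(b)=-\frac1b.
\]
The points $x_j$ and $1/\bar x_j$ are all distinct, and $|\phi_j(A)\psi_j(A)|\le|\mathcal R(P)|+N$. This is again a contradiction.

\emph{Other conics.} Identify the complex projective closure of $\Gamma$ with the Riemann sphere. For $x\in\Gamma$, the function $d(x,\cdot)$ is projection from $x$, and so is a M\"obius map. Its zero and pole are the second intersections of $\Gamma$ with the lines joining $x$ to the two circular points at infinity. As $\Gamma$ is not a circle, it contains neither circular point. Hence the zero and the pole are each injective functions of $x$. We can therefore greedily choose $x_1,\dots,x_m\in A$ so that the maps $\phi_j=d(x_j,\cdot)$ have distinct zeros and poles. Removing the $x_j$ from $A$ and taking $\psi_j=1/\phi_j$ shows that this case cannot occur.

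Thus $\Gamma$ is a line or circle which misses at most $2m$ points of $P$. This proves Theorem \ref{t:main}, given the proposition.

\begin{proof}[Proof of Corollary \ref{c:exact}]
By Theorem \ref{t:main} we may assume that all but $O(1)$ points lie on a line or circle. We finish as in \cite[Section 3]{KPR}, using the theorem of Stevens and Warren \cite{SW} that
\[
|B-B|+|f(B)-f(B)|\gg|B|^{13/10-\epsilon}
\]
for finite $B\subset\R$ and strictly convex or concave $f$.

For the line $\R$, there are $x_1,x_2\in P\setminus\R$ with $x_1\ne x_2,\bar x_2$. Put $\alpha_k(t)=\arg(t-x_k)$. Then $\alpha_1'/\alpha_2'$ is proportional to the nonconstant rational function $|t-x_2|^2/|t-x_1|^2$. For the unit circle we may assume that $P$ contains a real $x_1>0$ with $x_1\ne1$. Take $x_2\in P$ on the circle and put $\alpha_k(t)=\arg(e^{it}-x_k)$. Then $\alpha_1'/\alpha_2'=1+(1-x_1^2)/|e^{it}-x_1|^2$. In both cases, $\alpha_1$ is a strictly convex or concave function of $\alpha_2$ on each of $O(1)$ arcs. One arc contains $\Omega(N)$ points, and we take $B$ to be the set of values of $\alpha_2$ on them.
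\end{proof}

\subsection{An extremal rectangle}

Suppose that Proposition \ref{p:conic} fails along a sequence with $N\to\infty$. For fixed $N$, failure is a first order statement about the reals, so by the Tarski--Seidenberg principle we may assume that $P$ has algebraic coordinates. Let $K\subset\C$ be a number field which contains $P$ and $i$ and is closed under complex conjugation. We keep the conventions on places from Section \ref{ss:def}. Put
\[
\theta=\frac\epsilon{20},\qquad\gamma=\frac{\epsilon\theta}8,\qquad\beta=\frac\gamma{10},\qquad r=N^\gamma,\qquad n=\lceil r^{1/20}\rceil.
\]

By polynomial partitioning \cite[Theorem 4.1]{GK}, there is a nonzero real polynomial of degree $O(r)$ such that each \emph{cell}, that is, each component of the complement of its zero set, contains at most $N/r^2$ points of $P$. Discard the $O(rN^{1-\epsilon/10})=o(N)$ points on its factors of degree at most two. For distinct remaining points, put $c(p,q)=r^{-2}+1$ if they lie in the same cell, and $c(p,q)=r^{-2}$ otherwise. Let
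\[
\Lambda(Q)=\sum_{p\ne q\in Q}c(p,q).
\]
Then $\Lambda(P)\le2N^2/r^2$. By B\'ezout's theorem, all but $O(r)$ of the remaining points on any conic lie in $O(r)$ cells. So, by Cauchy--Schwarz, a conic contains $O(r+\sqrt{r\Lambda(Q)})$ points of any set $Q\subseteq P$.

A \emph{rectangle} is a product $X\times Y$ of disjoint nonempty subsets of $P$. A \emph{piece} is a nonempty subset $F$ of a row $\{x\}\times Y$ or of a column $X\times\{y\}$. Its \emph{price} is
\[
\pr(F)=\min_B\left(\frac{|d(F)B|}{(|F||B|)^{1-2\theta}}\right)^\theta,
\]
where $B$ ranges over the finite nonempty subsets of $K^*$. Since $|d(F)B|\ge|B|$, the minimum is attained and is at least $|F|^{-\theta}$. The \emph{cost} of $F$ is $|F|\pr(F)$. Using the same $B$ for a subset shows that
\begin{equation}\label{e:sub}
\operatorname{cost}(F')\le(|F'|/|F|)^{1-\theta}\operatorname{cost}(F)\qquad\text{for }F'\subseteq F.
\end{equation}
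Let $\cC(X,Y)$ be $\Lambda(X)+\Lambda(Y)$ plus the least total cost of partitioning every row and every column into pieces. \emph{Fix a rectangle which minimises $\cC(X,Y)/(|X||Y|)^{1-\beta}$}, together with optimal partitions, and write $\cC=\cC(X,Y)$. The roles of $X$ and $Y$ are symmetric.

For comparison, split $P$ into two halves and take the whole rows and columns as pieces. For such a piece $F$, the set $B=d(F)^{-1}$ satisfies
\[
|d(F)B|\le\min(|B|^2,N^{2-\epsilon})\le|B|N^{1-\epsilon/2}.
\]
Hence $\pr(F)\le(3N^{4\theta-\epsilon/2})^\theta\le r^{-2}$. By minimality $\cC\ll r^{-2}N^{2\beta}|X||Y|$, and so
\begin{equation}\label{e:C}
\cC\le r^{-7/4}|X||Y|.
\end{equation}
The lower bound on prices now gives $|X|,|Y|\ge r^2$. Since $\Lambda(X)\gg r^{-2}|X|^2$, we get $|X|\ll r^{1/4}|Y|$, and then $\Lambda(Y)\ll r^{-3/2}|Y|^2$. The same holds with $X,Y$ exchanged. Therefore
\begin{equation}\label{e:noconic}
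\text{every conic contains a proportion }O(r^{-1/4})\text{ of }X\text{ and of }Y.
\end{equation}

Similarities over $K$ multiply $d$ by a constant and do not affect prices. Put $\hat h=1+h$. Among the similarities sending a point of $X$ to $0$ and a point of $Y$ to $1$, apply one which minimises
\[
H=\E_X\hat h+\E_Y\hat h.
\]
By the minimality of the rectangle, deleting a point $y\in Y$ lowers $\cC$ by at most $\cC/|Y|$. The deletion removes the pieces in the column of $y$ and the terms $c(y,q)$. By \eqref{e:sub}, it also lowers the cost of each row piece $F$ meeting that column by at least $\pr(F)/2$. Multiply the resulting inequality by $\hat h(y)$, sum over $y$, and do the same for $X$. This gives
\begin{equation}\label{e:load}
\sum_F\pr(F)\sum_{(x,y)\in F}\big(\hat h(x)+\hat h(y)\big)+\sum_{p\ne q}c(p,q)\big(\hat h(p)+\hat h(q)\big)\ll\cC H.
\end{equation}
Here $F$ runs over the chosen pieces, and $p,q$ lie both in $X$ or both in $Y$.

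\subsection{The heights of the angles}

Our aim is to show that for independent uniform $x,x'\in X$ and $y,y'\in Y$,
\begin{equation}\label{e:eta}
\eta:=\E\,h\Big(\frac{d(x,y)}{d(x,y')}\Big)+\E\,h\Big(\frac{d(x,y)}{d(x',y)}\Big)=o(H).
\end{equation}
Write $\ell_v=\log|d|_v$, so that $\sum_v|\ell_v(x,y)|\ll\hat h(x)+\hat h(y)$. For a chosen piece $F$, fix a set $B$ attaining its price. Pick $a\in F$ and $b\in B$ uniformly and independently. Given $d(a)b$, the element $a$ is uniform on a set $E\subseteq F$, which we call a \emph{random fibre} of $F$. Note that
\begin{equation}\label{e:fibre}
\E\,|E|^{-1}=\frac{|d(F)B|}{|F||B|}\le\pr(F).
\end{equation}
We need three lemmata. The first says that the fibres detect the variation of $\ell_v$ on $F$.

\begin{lemma}\label{l:mom}
For every chosen piece $F$, place $v$ and $t\in\R$,
\[
\|\ell_v-t\|_{L^3(F)}\ll\|\ell_v-t\|_{L^1(F)}\ll\E\,|\E_E\ell_v-t|.
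\]
\end{lemma}

The second says that $n$ random directions have a much smaller common denominator than the trivial bound suggests. For independent uniform $x_1,\dots,x_n\in X$, put
\[
\delta_v(x,y)=\log^+\frac{\min(1,|\bar x-\bar y|_v)}{|x-y|_v},\qquad M(y)=\E\sum_v\max_{j\le n}\delta_v(x_j,y).
\]

\begin{lemma}\label{l:tail}
We have $\E_YM=o(nH)$.
\end{lemma}

The third compares a large subset of $Y$ with $X$. For $x_0\in X$ put $X_0=X\setminus\{x_0\}$ and
\[
f_v(p)=\log|p-x_0|_v,\qquad g_v(p)=\log|\bar p-\bar x_0|_v.
\]

\begin{lemma}\label{l:det}
Fix $\lambda\in(0,1)$ and let $N$ be large. Let $x_0\in X$ and $E\subseteq Y$ with $|E|\ge n^3$. Let $\tau_v\ge0$ be almost all zero, with $e^{\tau_v}\in|K^*|_v$. Suppose that, for each $v$, we have $|f_v|\le\tau_v$ on all but a proportion at most $\lambda$ of $E$, and likewise of $X_0$. Write $[f_v]$ for $f_v$ truncated to $[-\tau_v,\tau_v]$. Then, with an absolute implied constant,
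\[
\sum_v\big|\E_E[f_v]-\E_{X_0}[f_v]\big|\ll\lambda\sum_v\tau_v+\frac{\E_E(M+\hat h)+H\log n}{\lambda n}.
\]
The same holds with $g_v$ in place of $f_v$.
\end{lemma}

Choose $(x_0,y)\in X\times Y$ uniformly. Let $F$ be the row piece containing it and $E$ a random fibre of $F$, both regarded as subsets of $Y$. Let $E'$ be an independent copy of $E$ given $x_0$. Given $x_0$, a uniform point of $E$ is uniform in $Y$. On the row of $x_0$ we have $\ell_v=f_v-g_v$. We claim that
\begin{equation}\label{e:claim}
\E\sum_v|\E_E\ell_v-\E_{E'}\ell_v|=o(H).
\end{equation}

Consider first the event $|E|<n^3$. By \eqref{e:fibre}, its probability given $F$ is at most $n^3\pr(F)$. By Cauchy--Schwarz and Lemma \ref{l:mom}, it contributes to \eqref{e:claim}
\[
\ll\E\Big[\big(n^3\pr(F)\big)^{1/2}\big(\hat h(x_0)+\E_F\hat h+H\big)\Big]\ll(n^3/r)^{1/2}H=o(H).
\]
The second estimate uses Cauchy--Schwarz again, with \eqref{e:C} and \eqref{e:load}. The event $|E'|<n^3$ is symmetric.

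Now fix $x_0,E,E'$ with $|E|,|E'|\ge n^3$. Let $\rho$ be the sum of the uniform probability measures on $E$, $E'$ and $X_0$. Let $\tau_v(\lambda)$ be the least $\tau\ge0$ for which $\rho\{\max(|f_v|,|g_v|)>\tau\}\le\lambda$. Then
\[
\sum_{k\ge1}2^{-k}\sum_v\tau_v(2^{-k})\le2\sum_v\int\max(|f_v|,|g_v|)\,d\rho\ll H^*:=\hat h(x_0)+\E_E\hat h+\E_{E'}\hat h+H.
\]
So, for any fixed integer $I\ge1$, there is $\lambda\in[4^{-I},2^{-I}]$ such that $\tau_v=\tau_v(\lambda)$ satisfies $\lambda\sum_v\tau_v\ll H^*/I$. The error made by truncation is
\[
\big|\E_E\big(\ell_v-[f_v]+[g_v]\big)\big|\le\sqrt\lambda\,\|\ell_v\|_{L^2(E)}+2\lambda\tau_v,
\]
and similarly for $E'$. Apply Lemma \ref{l:det} to $f_v$ and $g_v$, on $E$ and on $E'$. The averages over $X_0$ cancel. We have $\E H^*\ll H$, and by Lemma \ref{l:mom}
\[
\E\sum_v\|\ell_v\|_{L^2(E)}\le\E\sum_v\|\ell_v\|_{L^2(F)}\ll H.
\]
With Lemma \ref{l:tail}, the large fibres therefore contribute $O(1/I+2^{-I/2}+o(1))H$. As $I$ is arbitrary, \eqref{e:claim} follows.

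Lemma \ref{l:mom} with $t=\E_{E'}\ell_v$ now gives $\E\sum_v|\ell_v(x_0,y)-\E_{E'}\ell_v|=o(H)$. By the triangle inequality the first term in \eqref{e:eta} is $o(H)$, and by symmetry so is the second.

\subsection*{Conclusion of the proof of Proposition \ref{p:conic}}

We recover the points from the directions, using a form of the theorem of Bolker and Roth \cite{BR} on the rigidity of $K_{3,3}$.

\begin{lemma}\label{l:rigid}
Let $p_1,p_2,p_3$ and $q_1,q_2,q_3$ be non-collinear triples in $\C^2$, such that no nonzero polynomial of degree at most two vanishes at all six points. If $(p_i'-q_j')\wedge(p_i-q_j)=0$ for all $i,j$, then $p_i'=ap_i+b$ and $q_j'=aq_j+b$ for some $a\in\C$ and $b\in\C^2$.
\end{lemma}

Choose $x_1,x_2,x_3\in X$ and $y_1,y_2,y_3\in Y$ at random. By \eqref{e:noconic}, with probability $1-o(1)$ neither triple is collinear and each point imposes a new linear condition on conics, so that the six lie on no conic. Apply the similarity sending $x_1,y_1$ to $0,1$, which divides $d$ by $d(x_1,y_1)$. By \eqref{e:eta} and Markov's inequality, we can fix a choice for which also
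\[
h(d(x_i,y_j)),\quad\E_{y\in Y}h(d(x_i,y)),\quad\E_{x\in X}h(d(x,y_j))\ \ll\ \eta\qquad(i,j\le3).
\]
Regard $x_i,\bar x_i,y_j,\bar y_j$, for $i,j\in\{2,3\}$, as eight independent unknowns. By Lemma \ref{l:rigid}, the nine linear equations $x_i-y_j=d(x_i,y_j)(\bar x_i-\bar y_j)$ determine them uniquely. By Cramer's rule they have height $O(1+\eta)$.

For $y\in Y$ put $t_i=d(x_i,y)$. Then
\begin{equation}\label{e:lines}
y-t_i\bar y=x_i-t_i\bar x_i\qquad(i=1,2,3).
\end{equation}
The $t_i$ are not all equal, so they determine $y$, and $h(y)\ll1+\eta+\sum_ih(t_i)$. The same applies to the points of $X$. The minimality of $H$ gives $H\ll1+\eta$. By \eqref{e:eta} it follows that $H\ll1$ and $\eta=o(1)$. Thus $\sum_ih(t_i)=o(1)$ for at least half of the points $y\in Y$.

Eliminating $y$ and $\bar y$ from \eqref{e:lines} gives the following equation, which also appears in \cite{BRW}:
\begin{equation}\label{e:six}
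\sum_{\rm cyc}\big((x_2-x_3)\,t_1+(\bar x_2-\bar x_3)\,t_2t_3\big)=0.
\end{equation}
We use a special case of a theorem of Bombieri and Zannier \cite{BZ}; see also \cite[Section 4.2]{BG}.

\begin{theorem}[Bombieri--Zannier]
There are absolute constants $c_0,C_0>0$ with the following property. Let $V\subset(\overline\Q^*)^3$ be defined by a polynomial of degree at most two. Then all but at most $C_0$ of the points $t\in V$ with $\sum_ih(t_i)\le c_0$ lie on a translate, contained in $V$, of a subtorus of positive dimension.
\end{theorem}

So for $\Omega(|Y|)$ points $y$ there is a nonzero integer vector $(k_1,k_2,k_3)$ such that $(t_iu^{k_i})_{i\le3}$ solves \eqref{e:six} for all $u\ne0$. Group the six terms of \eqref{e:six} according to the exponent of $u$. Each group has sum zero, and so has at least two terms. There are three cases, up to relabelling.
\begin{itemize}
\item If $k_1=k_2=k_3$, the three linear terms form a group.
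\item If $k_1=k_2\ne k_3$, then $k_3\ne0$, as otherwise $t_3$ would be alone in its group. Hence the group of $t_1$ does not involve $t_3$.
\item If the $k_i$ are distinct, each group has one linear and one quadratic term. We cannot have $2k_i=k_1+k_2+k_3$ for every $i$, so some group has the form $\{t_i,t_it_j\}$.
\end{itemize}
Thus either the sum of the linear terms vanishes, or a nonempty subsum involving only two of the $t_i$ does. Substitute $t_i=(y-x_i)/(\bar y-\bar x_i)$ and clear denominators. In the second case we obtain a polynomial of degree at most two in $y,\bar y$. It is nonzero, since any two of the $t_i$ are algebraically independent functions. In the first case we obtain $\sum_{\rm cyc}(x_2-x_3)(y-x_1)(\bar y-\bar x_2)(\bar y-\bar x_3)$. This is nonzero, as one sees by putting $\bar y=\bar x_1$, and it has degree at most two, as the coefficient of $\bar y^2$ vanishes. Hence $\Omega(|Y|)$ points of $Y$ lie on $O(1)$ conics. This contradicts \eqref{e:noconic}, and proves Proposition \ref{p:conic}.\qed

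\section{Proof of Lemmata}\label{s:lem}

We write $\Ent$ for Shannon entropy and $\mathsf h$ for the binary entropy function.

\begin{proof}[Proof of Lemma \ref{l:ent}]
Put $\kappa=\epsilon/8$, and choose the two partitions so as to maximise
\[
\Ent(a\mid a+b,Z,Z')+\kappa\Ent(Z)+\kappa\Ent(Z').
\]
The trivial partitions give at least $\frac\epsilon2\log N$. Hence the first term is at least $\frac\epsilon4\log N$. This term is the mean logarithm of the number of representations in (i), and that number is at most $N$. This proves (i).

Let $F$ be a part of $A$, let $a$ now be uniform in $F$, and let $\zeta$ be the indicator that $a$ lies in a given subset of $F$. Splitting $F$ according to $\zeta$ cannot increase the functional, so
\begin{equation}\label{e:sdpi}
\Ent(\zeta\mid a+b,Z')\ge\kappa\Ent(\zeta).
\end{equation}
The same holds with $A$ and $B$ exchanged, as the functional is symmetric.

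For (ii) we may assume that $s>0$. Let $U$ be $\ell(a)$ minus a median of $\ell$ on $Z$, and define $U'$ similarly from $b$ and $Z'$. Let $q(t)$ be the largest proportion of any part, in either partition, on which $\ell$ differs from its median by more than $t$.

Suppose that $\ell(b)$ is within $s$ of some function of $Z'$, except with probability $\sigma\le1/4$. For $a\in F$, the pair $(a+b,Z')$ then gives an estimate of $U$ which is correct to within $s$, except with probability $\sigma$. Among $t=3s,6s,\dots,3\lceil1/\sigma\rceil s$ there is one with $\Prob(|U-t|\le s)\le\sigma$. For this $t$ we can guess $\zeta=1_{U>t}$ with error probability at most $2\sigma$. By \eqref{e:sdpi} and Fano's inequality,
\[
\kappa\,\mathsf h(\Prob(U>t))\le\mathsf h(2\sigma).
\]
Here $\Prob(U>t)\le1/2$, and the lower tail is treated in the same way. So on every part of $A$ we have $\Prob(|U|>3\lceil1/\sigma\rceil s)\le\sigma'$, where $\sigma'\to0$ as $\sigma\to0$. Use this with $\sigma=2\sigma_0$, and then once more with $A,B$ exchanged and $\sigma=\sigma'$. For any prescribed $\tau=\tau(\epsilon)>0$, a small enough $\sigma_0$ thus gives $q(t_0)\le\tau$ for some $0<t_0\ll s$.

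We claim that for small $\tau$, the inequality $q(t)\le\tau$ implies $q(3t)\le q(t)/30$. Otherwise some part, say a part $F$ of $A$, has $\alpha:=\Prob(|U|>3t)>q(t)/30$. Let $\zeta=1_{|U|>3t}$. The event $\{|U+U'|>2t\}$ is determined by $(a+b,Z')$ and has probability at most $2q(t)$. The probability that it fails while $\zeta=1$ is at most $\alpha q(t)$, by independence. Hence \eqref{e:sdpi} gives
\[
\kappa\alpha\log(1/\tau)\le\kappa\,\mathsf h(\alpha)\le2q(t)\log2+\mathsf h(\alpha q(t))=O(\alpha),
\]
with an absolute implied constant. This is false for small $\tau$. Thus $q(3^kt_0)\le30^{-k}$ for all $k\ge0$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mom}]
Let $F_1\subseteq F$ and $B_1\subseteq B$ have proportions $\alpha,\alpha'>0$, and put $\rho=|d(F_1)B_1|/|d(F)B|$. Splitting $F_1$ off $F$ cannot lower the cost, so by \eqref{e:sub}
\[
\alpha\Big(\frac\rho{(\alpha\alpha')^{1-2\theta}}\Big)^\theta+(1-\alpha)^{1-\theta}\ge1.
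\]
By Bernoulli's inequality this implies both
\begin{equation}\label{e:rho}
\rho\ge\tfrac14(\alpha\alpha')^{1-2\theta}\qquad\text{and}\qquad\rho\ge(\alpha')^{1-2\theta}-O\big((1-\alpha)^{1-\theta}\big).
\end{equation}
Let $U$ and $U'$ be $\ell_v(a)$ and $\log|b|_v$, each minus a median. Put $p_F(t)=\Prob(U>t)$, $p_B(t)=\Prob(U'>t)$ and $p=\max(p_F,p_B)$. Let $\tau>0$ be small in terms of $\theta$, let $\sigma>0$ be small in terms of $\tau$, and take any $s>\|U\|_1/\sigma$.

The set $F_1=\{|U|\le s\}$ has $\alpha\ge1-\sigma$. The product sets of $d(F_1)$ with $\{U'\le t\}$ and with $\{U'>t+2s\}$ are disjoint. The second bound in \eqref{e:rho} therefore gives
\[
p_B(t+2s)^{1-2\theta}\le p_B(t)+O(\sigma^{1-\theta}).
\]
Since $p_B(0)\le1/2$, each step from $t\ge0$ to $t+2s$ lowers $p_B$ by a fixed positive amount, until it falls below $\tau$. Thus $p(t_0)\le\tau$ for some $t_0\ll s$.

Next, the product set formed from $\{U\le t\}$ and $\{U'\le t\}$ is disjoint from the one formed from $\{U>2t\}$ and $\{U'\ge0\}$. It is also disjoint from the one formed from $\{U\ge0\}$ and $\{U'>2t\}$. By \eqref{e:rho},
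\[
p(2t)^{1-2\theta}\ll p(t)^{1-\theta}.
\]
So $p(2t)\le p(t)/10$ for $t\ge t_0$. The lower tails are treated in the same way, and we obtain
\[
\|U\|_3+\|U'\|_3\ll\|U\|_1.
\]
This remains true when $U$ and $U'$ are centred at their means, as we now assume. The first inequality of the lemma follows.

Let $W=\E(U\mid d(a)b)=\E_E\ell_v-\E_F\ell_v$. As $U+U'$ is determined by $d(a)b$,
\[
\|U\|_1^2\le\E\,U(U+U')=\E\,W(U+U')\le\|W\|_1^{1/2}\|W\|_3^{1/2}\|U+U'\|_3\ll\|W\|_1^{1/2}\|U\|_1^{3/2}.
\]
Hence $\|U\|_1\ll\|W\|_1$. For any $t$, both $\|W\|_1/2$ and $|\E_F\ell_v-t|$ are at most $\E|\E_E\ell_v-t|$. This gives the second inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tail}]
Call a partition of a rectangle into rectangles \emph{thin} if each row and each column meets $(\log N)^{O(1)}$ of them. Refining all the rectangles by thin partitions, a bounded number of times, preserves this property. Given a linear order on $X\cup Y$, repeated halving yields a thin partition into rectangles $X'\times Y'$ in which one of $X',Y'$ entirely precedes the other.

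Fix $v$, and let $c_v=1$ if $v$ is finite and $c_v=2$ otherwise. There is a thin partition, each rectangle of which has a point $o\in K_v$ such that on this rectangle
\[
\rho_1\le|x-y|_v\le c_v\rho_1,\qquad\rho_1=\max(|x-o|_v,|y-o|_v).
\]
Indeed, at a finite place we order the points so that every disc meets them in an interval, and take $o$ weakly between $X'$ and $Y'$. At a complex place we order by real parts and then by imaginary parts, and take each coordinate of $o$ between those of $X'$ and $Y'$. Refine the partition so as to approximate $|\bar x-\bar y|_v$ by a function $\rho_2$ of the same kind.

For $t>0$ let $R=\{\min(1,\rho_2)>c_ve^t\rho_1\}\subseteq X\times Y$. Then
\[
\{\delta_v>t+2\log c_v\}\subseteq R\subseteq\{\delta_v>t\}.
\]
On each rectangle, $R$ is a Boolean combination of $O(1)$ inequalities between a function of $x$ and a function of $y$. Each of these is decided by a linear order. After further refinement, $R$ is therefore a union of rectangles $X'\times Y'$ of a thin partition. By the minimality of $X\times Y$ and the subadditivity of $u\mapsto u^{1-\beta}$,
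\[
\Prob(R)^{1-\beta}\,\cC\le\sum_{X'\times Y'\subseteq R}\cC(X',Y').
\]
On $R$ we have $|\ell_v|>t$ and $|x-y|_v<e^{-t}$. Restricting the chosen pieces to these rectangles and using \eqref{e:sub}, we bound the last sum by $(\log N)^{O(1)}$ times
\[
\sum_F|F|\pr(F)\,\Prob_F(|\ell_v|>t)^{1-\theta}+\sum_{p\ne q}c(p,q)\,1_{|p-q|_v<c_ve^{-t}},
\]
with the same ranges as in \eqref{e:load}. By Markov's inequality and Lemma \ref{l:mom},
\[
\int_0^\infty\Prob_F(|\ell_v|>t)^{1-\theta}\,dt\ll\|\ell_v\|_{L^3(F)}\ll\|\ell_v\|_{L^1(F)}.
\]
Also $\sum_v\log^+(c_v/|p-q|_v)\ll\hat h(p)+\hat h(q)$. Integrating over $t$, summing over $v$ and using \eqref{e:load}, we obtain
\[
\sum_v\int_0^\infty\Prob(\delta_v>t)^{1-\beta}\,dt\ll(\log N)^{O(1)}H.
\]
Consequently
\[
\E_YM\le\sum_v\int_0^\infty\min\big(1,n\Prob(\delta_v>t)\big)\,dt\ll n^{1-\beta}(\log N)^{O(1)}H=o(nH).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:det}]
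Complex conjugation permutes the places of $K$, so it suffices to treat $f_v$. Choose $y_1,\dots,y_n\in E$ and $x_1,\dots,x_n\in X_0$ uniformly and independently, and form the Loewner matrix
\[
L_{ij}=\frac{\bar y_i-\bar x_j}{y_i-x_j}.
\]

We first show that $\det L\ne0$ with probability $1-o(1)$. The $y_i$ are distinct with probability at least $1-1/n$. Assume this, and reveal the columns in turn. Take a nonzero vector $(a_i)$ annihilating the first $j-1$ columns. If column $j$ lies in their span, then $z=x_j$ satisfies $\sum_ia_i(\bar z-\bar y_i)/(z-y_i)=0$. This has the form $\bar z\,p(z)=q(z)$, with polynomials $p\ne0$ and $q$ of degree less than $n$. Apart from the roots of $p$, the solutions satisfy $\bar z=Q(z)$, where $Q=q/p$. If $\deg Q\le1$, they lie on a conic. Otherwise they are fixed points of the rational map $\bar Q\circ Q$, which has degree at least four, so there are at most $n^2$ of them. By \eqref{e:noconic}, the total probability of failure is $O(nr^{-1/4}+n^3/|X|)=o(1)$.

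Now fix $v$ and a sign, and put $s=\lfloor\lambda n\rfloor$ and $u(p)=(p-x_0)^{\pm s}$. The matrix with entries $L_{ij}(u(y_i)/u(x_j)-1)$ has rank at most $2s$. Indeed, for the plus sign its entries are
\[
(\bar y_i-\bar x_j)\sum_{l=0}^{s-1}(y_i-x_0)^l(x_j-x_0)^{-1-l},
\]
and the minus sign is similar. Let $e_v$ be the number of the $2n$ sample points at which $|f_v|>\tau_v$. Change the value of $u$ at these points so that $\log|u|_v=\pm s[f_v]$ on the whole sample, and put $L_{ij}'=L_{ij}u(y_i)/u(x_j)$. Then $L-L'$ has rank at most $k_v=2s+e_v$.

Let $L_I$ be the matrix whose rows with indices in $I$ come from $L$, and whose other rows come from $L'$. The polynomial
\[
\det\big(L'+t(L-L')\big)=\sum_It^{|I|}(1-t)^{n-|I|}\det L_I
\]
has degree at most $k_v$. Discard the higher powers of $t$ and put $t=1$. This expresses $\det L$ as a combination of the $\det L_I$ with $|I|\le k_v$, with integer coefficients of size at most $2^n$. Each term in the expansion of such a $\det L_I$ is a term of $\det L$, multiplied by $\prod_iu(y_i)/\prod_ju(x_j)$ with at most $2k_v$ factors omitted. Put
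\[
\Delta_v=\sum_i[f_v](y_i)-\sum_j[f_v](x_j).
\]
We have $\log|L_{ij}|_v\le\delta_v(x_j,y_i)+\log^+|\bar y_i-\bar x_j|_v$. Choosing the favourable sign, we get
\[
\log|\det L|_v\le-s|\Delta_v|+2sk_v\tau_v+\sum_i\Big(\max_j\delta_v(x_j,y_i)+\log^+|\bar y_i|_v+\log^+|\bar x_i|_v\Big)+O(n\log n)\,1_{v\mid\infty}.
\]
If $\det L\ne0$, the left side sums to zero over $v$, and this bounds $\sum_v|\Delta_v|$. If $\det L=0$, we use $|\Delta_v|\le2n\tau_v$ instead. Now take expectations, noting that $\E k_v\le4\lambda n$, and that sampling from $X_0$ rather than $X$ at most doubles the expectation of a nonnegative quantity. We obtain
\[
\frac1n\sum_v\E|\Delta_v|\ll(\lambda+o(1))\sum_v\tau_v+\frac{\E_E(M+\hat h)+H\log n}{s}.
\]
Since $\E\Delta_v=n(\E_E[f_v]-\E_{X_0}[f_v])$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:rigid}]
Let $\mathsf A,\mathsf B$ be the affine maps with $\mathsf Ap_i=p_i'$ and $\mathsf Bq_j=q_j'$. Let $\alpha$ be the affine function agreeing with $\mathsf Ap\wedge p$ at the $p_i$, and $\alpha'$ the one agreeing with $\mathsf Bq\wedge q$ at the $q_j$. The function
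\[
\alpha(p)+\alpha'(q)-\mathsf Ap\wedge q-\mathsf Bq\wedge p
\]
is affine in each variable and vanishes at all $(p_i,q_j)$, so it vanishes identically. Putting $q=p$ gives
\[
\mathsf Ap\wedge p-\alpha(p)=\alpha'(p)-\mathsf Bp\wedge p.
\]
This polynomial of degree at most two vanishes at all six points, and hence is zero. So the linear part of $\mathsf A$ is scalar, say $\mathsf Ap=ap+b$. The hypothesis now gives $(q_j'-aq_j-b)\wedge(p_i-q_j)=0$ for $i=1,2,3$. The vectors $p_i-q_j$ span $\C^2$, so $q_j'=aq_j+b$.
\end{proof}

\end{document}
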